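\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\N}{{\mathbb N}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\I}{{\mathbb I}}
\newcommand{\fb}{{\mathfrak b}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\fh}{{\mathfrak h}}
\newcommand{\fk}{{\mathfrak k}}
\newcommand{\fn}{{\mathfrak n}}
\newcommand{\gl}{{\mathfrak{gl}}}
\newcommand{\osp}{{\mathfrak{osp}}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\Ext}{{\rm Ext}}
\newcommand{\oa}{\bar{0}}
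\newcommand{\ob}{\bar{1}}
\newcommand{\ve}{\varepsilon}
\newcommand{\half}{\tfrac12}

\begin{document}

\title[BBW theory for arbitrary weights]{Bott-Borel-Weil theory for Lie superalgebras beyond the generic region}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the composition factors of all cohomology groups of Bott-Borel-Weil (BBW) theory, for every basic classical Lie superalgebra, every Borel subalgebra and every integral weight. For $\gl(m|n)$ and $\osp(m|2n)$, the generating function of the multiplicities of a simple module is an explicit product over the cups in its cup diagram. For these algebras we deduce a criterion for the vanishing of all cohomology, and we show that the cohomology has simple top and simple socle in a region containing the generic one. For $\gl(m|n)$ we also classify the weights with cohomology in exactly one degree.
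\end{abstract}

\maketitle

\noindent\textbf{MSC 2020 :} 17B10, 17B55, 14M30\\
\textbf{Keywords :} Bott-Borel-Weil theory, flag supervariety, translation functor, cup diagram, projective module, generic weight

\section{Introduction}

BBW theory for a Lie supergroup $G$ asks for the cohomology of the line bundles on the flag supervarieties $G/B$. Penkov solved this problem in \cite{Pe} for typical weights, and for algebras of type I with distinguished Borel subalgebra. For generic weights, that is, weights far from the walls, there is a single non-zero cohomology group, see \cite{PS}. Coulembier proved in \cite[Theorem 7.1]{Co} that this group has a simple quotient given by the star action. He also extended the concentration in one degree to relatively generic weights. Building on \cite{Ge,Ma}, he treated all weights for $\osp(m|2)$, $D(2,1;\alpha)$, $F(4)$ and $G(3)$ with distinguished Borel subalgebra.

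Other results concern $GL(2|1)$ with non-standard Borel subgroup \cite{Zu}, generic weights for certain parabolic subgroups \cite{GaN}, particular bundles on supergrassmannians \cite{GS1} and structure sheaves \cite{SS}. A recent survey is \cite{GrN}. The composition factors of the {\em Euler characteristic} are known from the work of Brundan \cite{Br} and of Gruson and Serganova \cite{GS2}. To our knowledge, the individual groups near the walls have remained unknown, both for $\gl(m|n)$ with a general Borel subalgebra and for general $\osp(m|2n)$ with any Borel subalgebra.

In this paper we remove all conditions on the weight and on the Borel subalgebra. Theorems \ref{main} and \ref{exc} give the multiplicity of every simple module in every cohomology group. For $\gl$ and $\osp$, the generating function of these multiplicities is either zero or a power of $t$ times a product of factors $1+t^{2a-1}$, all read off from a cup diagram. This extends the assertions on degrees and characters in \cite[Theorem 7.1]{Co} to all weights. By \cite[Corollary 1]{GS2}, it also computes the Kostant cohomology of all finite dimensional projective modules. For $\gl$ and $\osp$ we show moreover that the simple quotient in \cite[Theorem 7.1]{Co} is the entire top. We do not determine the extensions between the composition factors for general weights.

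The proof applies translation functors, used in \cite{Br,BS,GS2} to study projective modules, to the complex which computes the cohomology. For a suitable Borel subalgebra at most two terms of the resulting filtration survive. The extension between them is controlled by the action of the cohomology ring of $G$.

Section \ref{secprel} fixes notation and Section \ref{secrefl} deals with changes of Borel subalgebra. The formula for $\gl$ and $\osp$ is stated in Section \ref{secmain}. It is proved in Section \ref{secproof}, after a study of translation functors in Section \ref{sectrans} and of the cohomology ring in Section \ref{secsplit}. Applications are given in Section \ref{secappl}, and Section \ref{secexc} treats the exceptional algebras.

\section{Preliminaries}\label{secprel}

\subsection{Basic classical Lie superalgebras}
Let $\fg$ be general linear, orthosymplectic or exceptional, with Cartan subalgebra $\fh$, roots $\Delta$ and Weyl group $W$. Let $G$ be, respectively, $GL$, $SOSp$ or the simply connected supergroup. Weights $\lambda$ are characters of its maximal torus. Nothing is lost by this. The other integral weights are typical or arise by twisting with the supertrace, and the results for $\mathfrak{sl}$ and $\mathfrak{psl}$ follow from those for $\gl$ by restriction. As in \cite{GS2}, $\cF$ is the category of finite dimensional $G$-modules in which the parity of a weight vector is determined by its weight. Its duality fixing the simple modules is denoted by $\vee$.

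We allow all Borel subalgebras $\fb=\fh\oplus\fn$ containing $\fh$, so the even part of $\fb$ is not fixed. They correspond to the chambers of the real hyperplane arrangement of $\Delta$. The opposite of $\fb$ is $\overline{\fb}$. We always write $\nu=\lambda+\rho$. For $\gl(m|n)$ we add a fixed multiple of the supertrace to $\rho$ to make its coordinates integers. We call $\nu$ {\em regular} if it is orthogonal to no even root, and {\em singular} otherwise.

\subsection{Derived induction}
Complexes are graded homologically, and we write $tZ=Z[1]$. Allowing complexes indexed by $\half+\Z$, we obtain a direct sum of shifts $NZ$ for each $N\in\N[t^{\pm1/2}]$. The notation $Z\in Z_1\ast Z_2$ means that there is a distinguished triangle $Z_1\to Z\to Z_2\to tZ_1$. For a simple module $L$ we put
\[[Z:L]=\sum_k\,[H_k(Z):L]\,t^k.\]

For parabolic subgroups $Q\subset P$, let $\I_Q^P(Z)=(R\,{\rm ind}_Q^P\,Z^\ast)^\ast$, a functor between bounded derived categories of finite dimensional modules. We use its standard properties, see \cite{GS1,GaN}. It is transitive, it is left adjoint to restriction, and $\I_Q^P(M\otimes Z)\cong M\otimes\I_Q^P(Z)$ naturally in the complex of $P$-modules $M$. The object $\I_B^P(\C_\lambda)$ is inflated from the corresponding object for the Levi subgroup. We define
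\[d(\fb,\nu)=\half\sum_{\alpha\in\Delta^+_{\oa}}\bigl(1-{\rm sgn}\langle\nu,\alpha^\vee\rangle\bigr),\qquad {\rm sgn}(0)=0,\]
\[X(\fb,\nu)=\I_B^G(\C_{\nu-\rho}),\qquad Y(\fb,\nu)=t^{-d(\fb,\nu)}X(\fb,\nu).\]
The cohomology groups of BBW theory are then
\[\Gamma_k(G/B,\C_\lambda)=H^k(G/B,G\times_B\C_{-\lambda})^\ast=H_k(X(\fb,\nu)).\]
They admit the central character of $\lambda$, and $\Gamma_0$ is the maximal finite dimensional quotient of the Verma module $M_\lambda$. A given simple module occurs for only finitely many $\lambda$. See \cite[Sections 3 and 5]{Co} for these facts. Serre duality \cite{Pe}, combined with the Chevalley automorphism, reads
\begin{equation}\label{serre}
H_k(Y(\fb,\nu))\cong H_{-k}(Y(\overline{\fb},\nu))^\vee.
\end{equation}

\subsection{Projective modules}
Let $\cE(\lambda)$ be the class of $X(\fb,\nu)$ in the Grothendieck group. By the character formula in \cite[Proposition 1]{GS1}, it is zero for singular $\nu$, while for regular $\nu$ the class of $Y(\fb,\nu)$ depends only on $W\nu$. For projective $P\in\cF$, let $\langle P,-\rangle$ be the additive function $\dim\Hom(P,-)$.

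\begin{lemma}\label{det}
A projective module $P\in\cF$ is determined up to isomorphism by the numbers $\langle P,\cE(\lambda)\rangle$.
\end{lemma}
\begin{proof}
Let $\cL_k\Gamma$ be the derived Bernstein functors. They commute with restriction to $\fg_{\oa}$ and send $M_\lambda$ to $\Gamma_k(G/B,\C_\lambda)$, see \cite[Sections 3 and 4]{Co}. The function $\chi(M)=\sum_k(-1)^k\langle P,\cL_k\Gamma M\rangle$ is additive on category $\cO$. By the central characters of $\fg_{\oa}$, there is a finite set $\Omega$ such that $\chi(M)=0$ whenever $M$ has no weight in $\Omega$.

For simple $L\in\cF$ we have $\cL_k\Gamma L\cong L\otimes H_k(\fg_{\oa},\fh;\C)$ over $\fg_{\oa}$, so $\chi(L)=|W|\langle P,L\rangle$. The class of $L$ is a finite combination of Verma modules and of simple modules without weights in $\Omega$. Since one $\Omega$ serves for any two projective modules, the given numbers determine all $\langle P,L\rangle$.
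\end{proof}

\section{Reflections}\label{secrefl}

Put $\Delta_\nu=\{\alpha\in\Delta\,|\,(\nu,\alpha)=0\}$ and $\Delta_\nu^+=\Delta_\nu\cap\Delta^+$. The following is a form of the technique of Demazure \cite{De} and Penkov \cite{Pe}, see also \cite[Section 6]{Co}.

\begin{proposition}\label{refl}
The object $Y(\fb,\nu)$ depends only on the $W$-orbit of the pair $(\nu,\Delta^+_\nu)$. It is zero if $\Delta_\nu^+$ has a non-isotropic simple root.
\end{proposition}
\begin{proof}
Conjugation by $W$ does not change $Y$. Two chambers with the same $\Delta_\nu^+$ are joined, by convexity, by a gallery crossing only walls of roots outside $\Delta_\nu$. So let $\fb,\fb'$ be adjacent along $\alpha$, with $(\nu,\alpha)\neq0$. They generate a parabolic subgroup $P$ with Levi factor of type $\gl(1|1)$, $\mathfrak{sl}(2)$ or $\osp(1|2)$. The objects $\I_B^P(\C_{\nu-\rho})$ and $\I_{B'}^P(\C_{\nu-\rho'})$ are shifts of the same typical simple module. For $\gl(1|1)$ both lie in degree $0$. In the other cases the degree is $0$ or $1$, according as the positive even coroot of the Levi factor is positive or negative on $\nu$. This matches the change in $d$.

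If $\alpha$ is simple in $\Delta_\nu^+$, we may therefore assume that it is simple in $\Delta^+$. If it is non-isotropic, it is even by integrality, and $\I_B^P(\C_\lambda)=0$ by the case of $\mathfrak{sl}(2)$.
\end{proof}

\section{BBW theory for $\gl$ and $\osp$}\label{secmain}

Until the end of Section \ref{secappl}, $\fg$ is $\gl(m|n)$, $\osp(2m+1|2n)$, or $\osp(2m|2n)$ with $m>0$. We speak of types A, B and D. The set $I$ of {\em positions} is, respectively, $\Z$, $\half+\N$ or $\N$. The position $0$ in type D, and only in type D, is called the {\em origin}. The natural module is $V$, and $\fh^\ast$ has the usual orthogonal basis with $(\epsilon_i,\epsilon_i)=1=-(\delta_j,\delta_j)$.

\subsection{The diagram of a line bundle}
Each $\fb$ is defined by the lexicographic order for some basis $\ve_1,\dots,\ve_{m+n}$ of $\fh^\ast$ consisting of weights of $V$. This {\em presents} $(\fb,\nu)$ as a sequence of letters, where the $i$-th letter has {\em sign} $s_i=(\ve_i,\ve_i)$ and {\em value} $a_i=(\nu,\ve_i)$.

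For $x\in I$, let $w_x$ be the word in $+$ and $-$ formed by the letters of value $x$. In types B and D, for $x>0$, append the letters of value $-x$ in reverse order. The {\em diagram} of $(\fb,\nu)$ is $f=(w_x)_{x\in I}$. If the word at the origin is empty, $f$ also carries the {\em indicator} $\eta={\rm sgn}\prod_i(\nu,\epsilon_i)$.

The system $\Delta_\nu$ has one factor for each word. It is orthosymplectic at the origin and general linear elsewhere. Hence all simple roots of $\Delta^+_\nu$ are isotropic if and only if each word is one of
\[A_p^+=(+-)^p,\quad A_p^-=(-+)^p,\quad C_p^+=+(-+)^p,\quad C_p^-=-(+-)^p,\]
with $p\ge0$, and the word at the origin does not end in $-$. We then call $f$ {\em alternating}. An alternating diagram determines the orbit of $(\nu,\Delta_\nu^+)$. By Proposition \ref{refl} we may write $Y(f)$ for any $f$, and we may interleave the words as we like when choosing a presentation. We write $C_p$ for either of $C_p^\pm$.

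The {\em charge} $\kappa(x)$ is the number of $+$ minus the number of $-$ in $w_x$. The central character determines the sums $\sum_is_ia_i^l$ (for even $l$ in types B and D), and hence $\kappa$. So $\cF=\bigoplus_\kappa\cF_\kappa$. Positions of charge zero are {\em vertices} and the others are {\em cores}. For alternating $f$, let $n_x=\lfloor|w_x|/2\rfloor$. The {\em mark} $\sigma_x$ is $\pm1$ if $w_x=A_p^\pm$ with $p>0$ and $x$ is not the origin, and then $x$ is called marked. Otherwise $\sigma_x=0$. The atypicality $r=\sum_xn_x$ depends only on $\kappa$.

\subsection{Cup diagrams}
A {\em cup diagram} $c$ of charge $\kappa$ consists of $r$ non-crossing cups $(i,j)$, $i<j$, whose ends are distinct vertices, such that each vertex between the ends of a cup is itself an end. In types B and D, a cup $(i,j)$ with $i\ne0$ may be {\em dotted}, provided it lies inside no other cup and each vertex to its left is an end. If the origin is a vertex but not an end, $c$ also carries an indicator $\eta=\pm$.

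Take commuting variables $z_x$ and $y_\pm$, with $z_x=0$ at the origin. Let $z^f$ be the product of the $z_x$ over the marked vertices, multiplied by $y_\eta$ if $f$ has an indicator. For projective $P\in\cF_\kappa$ put
\[e(P)=\sum_f\langle P,Y(f)\rangle\,z^f,\]
where $f$ runs over the regular diagrams of charge $\kappa$ without negative marks. We use the following known description of the projective modules. It is due to \cite{Br} in type A and to \cite[Theorems 1--4]{GS2} in types B and D. For the language of dotted cups see \cite{ES,HNS}.

\begin{theorem}[Brundan, Gruson-Serganova]\label{proj}
The simple modules $L(c)$ in $\cF_\kappa$ are labelled by the cup diagrams of charge $\kappa$, in such a way that their projective covers satisfy
\[e(P(c))=y(c)\prod_{(i,j)\ {\rm undotted}}(z_j+z_i)\prod_{(i,j)\ {\rm dotted}}(z_j-z_i).\]
Here $y(c)$ is $y_\eta$ if $c$ has an indicator, $y_++y_-$ if the origin is an end, and $1$ otherwise.
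\end{theorem}

In the conventions of \cite{GS2}, the weight diagram of $L(c)$ has a cross at the left end of each undotted cup, and a cross at the tail for each dotted cup. In type B, a cup starting at $\half$ gives the sign $(-)$ if it is dotted and $(+)$ if not.

\subsection{The multiplicity formula}
Let $f$ be alternating and let $c$ have the same charge. For a cup $\gamma=(i,j)$ of $c$, set
\[p=\sum_{i<x<j}n_x-\#\{\mbox{cups inside }\gamma\},\qquad q=\sum_{x<i}n_x-\#\{\mbox{cups left of }\gamma\},\]
\[h_\gamma=\begin{cases}
2q+p+\half(3n_i+n_j-1)&\mbox{if $\gamma$ is dotted,}\\
p+\half(2n_i+n_j-1)&\mbox{if $i$ is the origin,}\\
p+\half(n_i+n_j-1)&\mbox{otherwise.}
\end{cases}\]
An {\em orientation} of $\gamma$ is a sign $\tau=\pm1$ such that $\sigma_j\in\{0,\tau\}$, and such that $\sigma_i\in\{0,-\tau\}$ if $\gamma$ is undotted and $\sigma_i\in\{0,\tau\}$ if $\gamma$ is dotted. We put
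\[R_\gamma=\sum_{{\rm orientations}\ \tau}t^{\tau h_\gamma}\quad\mbox{if }h_\gamma\ge0,\qquad R_\gamma=0\quad\mbox{if }h_\gamma<0.\]

\begin{theorem}\label{main}
Consider any Borel subalgebra $\fb$ and any weight $\lambda$, and let $f$ be the diagram of $(\fb,\lambda+\rho)$. If $f$ is not alternating, all cohomology vanishes. If $f$ is alternating, $L(c)$ can occur only if $c$ has the charge of $f$, and the same indicator in case both have one. For such $c$,
\[\sum_k\,[\Gamma_k(G/B,\C_\lambda):L(c)]\,t^k\;=\;t^{d(\fb,\lambda+\rho)}\prod_{\gamma\in c}R_\gamma.\]
\end{theorem}

\begin{example}
Take $\osp(5|4)$, the distinguished Borel subalgebra and $\lambda=0$. Then $w_{1/2}=w_{3/2}=A_1^-$ and $d=3$. Number the vertices $1,2,\dots$ and write $\bullet$ for a dot. The diagrams which occur are $(12)^\bullet(34)^\bullet$, $(14)^\bullet(23)$ and $(14)(23)$, with generating functions $1+t^3$, $t^2$ and $t^3$. The first is the trivial module.
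\end{example}

\section{Translation functors}\label{sectrans}

For $a\in I$, let $F_a$ be the summand of $V\otimes-$ which moves a unit of charge from $a$ to $a+1$, and let $E_a$ be the summand of $V^\ast\otimes-$ which moves it back. In type B, let $S$ be the summand of $V\otimes-$ preserving the charge. These functors are exact and have exact adjoints. If $a$ is a core other than the origin and $a+1$ is a vertex, $T$ denotes the one of $E_a,F_a$ which interchanges the two charges.

We write $Y(u,v)$ to display the words at $a$ and $a+1$, the other words being fixed and alternating. For a non-empty alternating word $u$, let $u^\uparrow$ be the alternating word with the same first letter and two more letters.

\begin{proposition}\label{rules}
{\rm(i)} Let $(u,v)$ be alternating, with $u,v$ non-empty. If $a$ is the origin, assume that $|v|$ is odd. Then
\[Y(u^\uparrow,v)\cong t^{(\sigma_a+\sigma_{a+1})/2}\,Y(u,v^\uparrow).\]

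{\rm(ii)} For $|v|$ even, $TY(C_0,v)\cong Y(v,C_0)$. For $p>0$,
\[TY(C_p,\emptyset)\in t^{-p/2}Y(A_p^-,C_0)\ast t^{p/2}Y(A_p^+,C_0).\]

{\rm(iii)} Let $a$ not be the origin, $|u|=2p$ and $|v|=2q$. If $p+q>0$ and the undotted cup $(a,a+1)$ has an orientation $\tau$, then
\[E_aY(u,v)\cong t^{\tau(p+q-1)/2}\,Y(C_0^+,C^-_{p+q-1}).\]
Otherwise $E_aY(u,v)=0$.

{\rm(iv)} In type B, displaying the word at $\half$, $SY(A_p^\sigma)\cong t^{\sigma p}Y(A_p^{-\sigma})$.

{\rm(v)} At the origin, for $p\ge0$ and $q>0$,
\begin{align*}
E_0Y(A_p^-,A_q^\sigma)&\cong t^{\sigma(p+(q-1)/2)}\,Y(C_p^+,C^-_{q-1}),\\
F_0Y(C_p^+,A_q^\sigma)&\cong t^{\sigma(p+q/2)}\,Y(A^-_{p+1},C^+_{q-1}).
\end{align*}

{\rm(vi)} At the origin, for $p>0$,
\begin{align*}
E_0Y(A_p^-,\emptyset)&\in t^{1/2-p}Y(C^+_{p-1},C_0^-)\ast t^{p-1/2}Y(C^+_{p-1},C_0^-),\\
F_0Y(C_p^+,\emptyset)&\in t^{-p}Y(A_p^-,C_0^+)\ast t^{p}Y(A_p^-,C_0^+).
\end{align*}
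For $p=0$ the first object is zero, and the second is the direct sum of the objects $Y(\emptyset,C_0^+)$ for both indicators.
\end{proposition}

We refer to (i) as {\em sliding a pair}. Sliding between two cores causes no shift.

\begin{proof}
By the tensor identity, $V\otimes X(\fb,\nu)$ is filtered by the $X(\fb,\nu+\ve)$, for $\ve$ a weight of $V$, with larger weights giving subobjects. The same holds for $V^\ast$. Adding $\pm\ve_i$ changes $a_i$ by $\pm s_i$. Only terms with alternating diagram survive. In particular, a letter can leave an alternating word only at one of its ends. For $\ve=\pm\ve_i$, the definition of $d$ gives
\begin{equation}\label{shift}
d(\fb,\nu+\ve)-d(\fb,\nu)=\half\bigl(\#\{\ve'>\ve\}-\#\{\ve'<\ve\}\bigr)\mp\theta.
\end{equation}
Here $\ve'\neq\pm\ve$ runs over the non-zero weights of $V$ (or $V^\ast$) which have the parity of $\ve$ and satisfy $(\nu,\ve')\in\{(\nu,\ve),(\nu+\ve,\ve)\}$. The term $\theta$ comes from the even root proportional to $\ve$. It is $1$ if the value passes between $\pm\half$, it is $\half$ if a letter $-$ enters or leaves the origin, and it is $0$ otherwise. All shifts below are instances of \eqref{shift}. Values are taken in $I$ unless stated otherwise.

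(i) Let $s$ and $s'$ be the first letters of $u$ and $v$. Take the presentation consisting of $s$ with value $a$, then $-s$ with value $a+1$, then $u$, then $v$. Its object is zero, as the word at $a$ begins with $ss$. Apply $F_a$ if $s=+$ and $E_a$ if $s=-$. A surviving term must move one of the first three letters. Moving the second gives $(u^\uparrow,v)$. Of the other two, only the first survives if $s'=s$, and only the third if $s'=-s$. It gives $(u,v^\uparrow)$. At the origin, a move to the value $-1$ produces the word $(-s)vs$, which is not alternating since $|v|$ is odd.

Let $N_\pm$ be the number of letters $\pm$ in $uv$. If $a$ is the origin, count the letters of $u$ twice and add $1$ to $N_-$. In all cases $N_+-N_-=s+s'-\sigma_a-\sigma_{a+1}$. The three moves have shifts
\[-sN_s/2,\qquad -sN_{-s}/2,\qquad s(1-N_s/2).\]
Since the extension of the two surviving terms is zero, the term of the later letter is $t^s$ times that of the earlier one. So $Y(u^\uparrow,v)\cong t^eY(u,v^\uparrow)$ with $2e=N_--N_++s+s'$, as claimed.

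(ii) If $v$ is empty, the surviving terms move the first or the last letter of $C_p$. If $v=A_q^\sigma$ with $q>0$, place the letter $C_0$ next to the end of $v$ with the same sign. Only the move of the other end of $v$ survives. It gives $t^{\sigma(q-1)/2}Y(A_1^\sigma,C_{q-1})$, which is $Y(v,C_0)$ by (i).

(iii) If $v$ is empty, only the letter $-$ at an end of $u$ can move. Otherwise, place $u$ next to the end $-$ of $v$. Then only the end $+$ of $v$ can move, and this term survives precisely when $\sigma_a\ne\sigma_{a+1}$. Finally use (i).

(iv) For $p=0$ only the zero weight of $V$ contributes. For $p>0$, place the word last. The weights $0,\pm\ve_{m+n}$ form a subquotient $V'$ of $V$ for the minimal parabolic subgroup $P$ of the root $\ve_{m+n}$. As $a_{m+n}=\half$, the object $\I_B^P(\C_\lambda)$ is a shift of a one dimensional module. Its tensor product with $V'$ is therefore the induced object with last value $\frac32$, which has a different charge. Of the remaining weights, only the one negating the value of the first letter of the word contributes.

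(v) Place the letters of $v=A_q^\sigma$ before those at the origin, either with value $1$, or reversed with value $-1$. Make the choice for which the last of them is $-$ in the case of $E_0$, and $+$ in the case of $F_0$. Then no letter can leave the origin, and the only surviving term moves the first letter to the origin.

(vi) Only the first letter at the origin can move, to either of the values $\pm1$. For $F_0$ and $p=0$, place this letter last. Then $\C_{\ve_{m+n}}\oplus\C_{-\ve_{m+n}}$ is a subquotient of the $B$-module $V$, so the extension splits.
\end{proof}

\section{The action of the cohomology ring}\label{secsplit}

The aim of this section is the following result on the extensions in Proposition \ref{rules}.

\begin{proposition}\label{split}
Let $g$ be an alternating diagram whose non-empty words have odd length and occupy an interval, starting at $\min I$ in types B and D. Assume that Theorem \ref{main} holds for $g$. Let $Z\in N_1Y(g)\ast N_2Y(g)$ be obtained from some $Y(f)$ by translation functors. Then
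\[Z\cong\bigl(N_1+N_2-(1+t)N_0\bigr)\,Y(g)\]
for some $N_0\in\N[t^{\pm1/2}]$ with $N_0\le N_1$ and $tN_0\le N_2$ coefficientwise.
\end{proposition}

Let $\cH(\fg)=\Ext^\bullet_{\cF}(\C,\C)=S(\fg_{\ob}^\ast)^{\fg_{\oa}}$, see \cite{BKN}. We call $Z$ {\em null} if $x\otimes{\rm id}_Z=0$ for all $x\in\cH(\fg)$ of positive degree. Such $x$ restrict to zero on $B$, since $H^k(\fn,\C)^{\fh}=0$ for $k>0$. By the tensor identity, each $Y(f)$ is null. So are its images under translation functors.

We need the following case of classical invariant theory, see also \cite{BKN}. For $\gl(r+1|r)$ and $\gl(r|r+1)$, put $b=1$. For $\osp(2r+3|2r)$, $\osp(2r+2|2r)$ and $\osp(2r+1|2r+2)$, put $b=2$. For these five algebras, $\cH$ is the polynomial ring on the functions
\begin{equation}\label{inv}
y\mapsto{\rm tr}\bigl(y^{2ba}|_{V_{\oa}}\bigr),\qquad 1\le a\le r.
\end{equation}
The next lemma uses Koszul objects, familiar from the theory of support varieties \cite{BIK}.

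\begin{lemma}\label{koszul}
For these five algebras there is an object $K$, whose homology has $2^r$ composition factors, all trivial, with the following properties. The space $\Hom(K,t^k\C)$ is $\C$ for $k=0$ and zero otherwise. Each null object with only trivial composition factors is a direct sum of shifts of $K$.
\end{lemma}
\begin{proof}
Complete the generators $x_a$ to triangles $K_a\to\C\to t^{2ba}\C$ and put $K=K_1\otimes\cdots\otimes K_r$. As the $x_a$ form a regular sequence, $\Hom^\bullet(K,\C)=\cH/(x_1,\dots,x_r)=\C$. Let $Z$ have only trivial composition factors. By induction on its length, taking $H_k$ gives an isomorphism $\Hom(t^kK,Z)\cong H_k(Z)$. Hence a morphism between sums of shifts of $K$ vanishes if it vanishes on homology.

It follows that $K\otimes Z$ is a sum of shifts of $K$. Indeed, if the length of $Z$ exceeds one, then $Z\in Z_1\ast Z_2$ with $Z_1,Z_2$ shorter and with connecting morphism zero on homology. By induction, this morphism becomes zero after tensoring with $K$.

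If $Z$ is null, it is a summand of each $K_a\otimes Z$, and thus of $K\otimes Z$. Since ${\rm End}(K)=\C$, the Krull-Schmidt property concludes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{split}]
After sliding, the leftmost word of $g$ is $C_r^s$ and the other non-empty words are single letters. Exactly one cup diagram has all $h_\gamma\ge0$. It consists of $r$ nested cups around the interval in type A, and of $r$ consecutive dotted cups otherwise. Its numbers $h_\gamma$ are $ba-\half$ for $1\le a\le r$. So the homology of $Y(g)$ has $2^r$ composition factors, all isomorphic to one simple module $L$, and it starts in degree $-\sum h_\gamma$.

We choose a presentation as follows. In type A, take the single letters $+$ by decreasing value, then $C_r^s$, then the single letters $-$ by increasing value. Then $d=r^2/2$. In types B and D, take the single letters by decreasing position, giving the value $\pm x$ to a letter $\pm$ at $x$. Follow them by $C_r^s$, with all values $s\min I$. Then $d=r^2+r/2$. In both cases $d=\sum h_\gamma$. So $X=X(\fb,\nu)$ has $H_0(X)\neq0$, and $L$ has highest weight $\lambda$. Consequently $\Hom(X,t^kL)=H^k(\fn,L)_\lambda$ is $\C$ for $k=0$ and zero otherwise.

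The letters of $C_r^s$ define a factor $\fg'$ of a Levi subalgebra. It is one of the five algebras above, and $\lambda$ is a character of this Levi subalgebra. For $M\in\cF$, take the sum of the weight spaces whose coordinates at the single letters agree with those of $\lambda$, and twist it by $-\lambda$. This is an exact functor $M\mapsto\overline M$ to $\fg'$-modules, with $\overline L=\C$. The functions \eqref{inv} extend to $\fg$, so $\cH(\fg)\to\cH(\fg')$ is onto and the functor preserves null objects. Lemma \ref{koszul} and a count of composition factors give $\overline X\cong K$.

The induced map $\Hom(t^kX,Z')\to\Hom(t^kK,\overline{Z'})$ is bijective when $Z'$ is a shift of $L$, and hence whenever all composition factors of $Z'$ are $L$. By Lemma \ref{koszul} there is an isomorphism $NK\to\overline Z$ for some $N$. It lifts to a morphism $NX\to Z$, which is an isomorphism because $\overline L\ne0$. Finally, $N$ is read off from $\Hom^\bullet(Z,L)$, and the long exact sequence of the given triangle yields the stated form.
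\end{proof}

\section{Removing a cup}\label{secproof}

A cup $\gamma=(i,j)$ is {\em minimal} if it is undotted and joins neighbouring vertices, or is dotted and joins the first two vertices. Put $J=[i,j]$ in the first case and $J=[\min I,j]$ in the second. The polynomial $R_\gamma$ then depends only on $f$ and $\gamma$.

We define a functor $\Theta_\gamma$. For undotted $\gamma$, move the vertex $j$ to $i+1$ by functors $T$ and apply $E_i$. For dotted $\gamma$ in type B, move $i$ to $\half$ and apply $S$. For dotted $\gamma$ in type D, move $i$ to $1$ and apply $F_0$. In both dotted cases, follow this by the functor of the undotted cup $(\min I,j)$.

After $\Theta_\gamma$, all positions in $J$ are cores. If $\gamma\in c$, let $c'$ be the cup diagram of the new charge obtained by deleting $\gamma$. Let $f'$ be an alternating diagram of the new charge which agrees with $f$ outside $J$, with the indicator of $f$ if one is needed. By sliding, $Y(f')$ is independent of choices. The sum $\sum_{x\in J}n_x$ has dropped by one. If it was zero, then $R_\gamma=0$ and we put $Y(f')=0$. For dotted $\gamma$, erasing its dot gives $\gamma^\circ$ and $c^\circ$.

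\begin{lemma}\label{cupP}
The adjoint $\Theta_\gamma^\ast$ sends $P(c')$ to $P(c)\oplus P(c^\circ)$ if $\gamma$ is dotted in type D, and to $P(c)$ otherwise.
\end{lemma}
\begin{proof}
Apply Proposition \ref{rules} to regular diagrams and pass to the Grothendieck group, where singular terms vanish. This gives the effect of the adjoint functors on $e(P)$. The adjoint of $T$ renames a variable. That of $E_i$ multiplies by $z_i+z_{i+1}$, and also by $y_++y_-$ at the origin. That of $S$ negates $z_{1/2}$, and that of $F_0$ sets $y_\pm=1$. As $2z_j=(z_j-z_i)+(z_j+z_i)$, the claim follows from Theorem \ref{proj} and Lemma \ref{det}.
\end{proof}

\begin{proposition}\label{cupY}
Let $f$ be alternating of atypicality $r$ and let $\gamma$ be minimal. Assume Theorem \ref{main} in atypicality less than $r$, for all algebras of types A, B and D. Then $\Theta_\gamma Y(f)$ is isomorphic to $(R_\gamma+R_{\gamma^\circ})Y(f')$ if $\gamma$ is dotted in type D, and to $R_\gamma Y(f')$ otherwise.
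\end{proposition}
\begin{proof}
We first explain how to {\em localise} to an interval $J'$. Choose a presentation in which the letters in $J'$ come last. They define a general linear subalgebra $\fk$. In types B and D, if $J'$ starts at $\min I$, we may instead take the orthosymplectic one. Let $P\supset B$ have Levi subalgebra $\fk+\fh$. By transitivity, for a suitable character $\mu$, the functor $\Phi=\I_P^G(\C_\mu\otimes-)$ sends the objects $X$ for $\fk$ to those for $\fg$, restoring the other letters.

On objects filtered by $X$'s with letters in $J'$, the functor $\Phi$ commutes with the translation functors acting within $J'$. This follows from the tensor identity, since the other subquotients of the $P$-modules $V$ and $V^\ast$ give different charges. (For general linear $\fk$ and the functor $E_0$ at the origin, this requires that there be no letter at the origin yet, as will be the case.) In each use below, the roots outside $\fk$ contribute equally to $d$ for the initial and the final diagram. So it suffices to prove the isomorphism for $\fk$, where Proposition \ref{split} applies to the final diagram.

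Let $p$ and $q$ be as in the definition of $h=h_\gamma$. In Cases 1--3, $\gamma$ is undotted.

\medskip\noindent{\em Case 1: $i$ or $j$ is marked.}
If $j$ is marked, slide the $p$ pairs between $i$ and $j$ into $w_j$, which gives the factor $t^{\sigma_jp/2}$. Otherwise slide them into $w_i$, which gives $t^{-\sigma_ip/2}$. By Proposition \ref{rules}(ii), the functors $T$ now cause no shift. Part (iii) or (v) then gives zero if there is no orientation, and the total shift $\tau h$ if $\tau$ is the orientation.

\medskip\noindent{\em Case 2: $w_i$ and $w_j$ are empty.}
For $p=0$ we obtain zero, and $h<0$. For $p>0$, slide all pairs to $i+1$ and move $j$ to $i+2$. Localise to $[i,i+2]$, with $\fk=\gl(p+1|p)$ or $\gl(p|p+1)$. Parts (ii) and (iii) give
\begin{equation}\label{two}
\Theta_\gamma Y(f)\in t^{-h}Y(f')\ast t^{h}Y(f').
\end{equation}
By Proposition \ref{split}, this object is $R_\gamma Y(f')$, unless $h=\half$ and it is zero.

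We exclude the last possibility. If $h=\half$, the atypicality over $\fk$ is one. Every cup other than $\gamma$ falls under the case $p=0$, so its functor kills $Y(f)$. If $\Theta_\gamma$ did so too, Lemma \ref{cupP} would give $Y(f)=0$. But $\lambda$ is a character of $\fk$, so $\Gamma_0\neq0$.

\medskip\noindent{\em Case 3: $i$ is the origin, $w_i$ is non-empty and $w_j$ is empty.}
Slide all pairs to the origin, which causes no shift, and move $j$ to $1$. Localise to $[0,1]$, with $\fk=\osp(2l|2l)$ for $l=n_0+p$. Here $\lambda=0$. Part (vi) gives \eqref{two}, and we conclude as in Case 2.

\medskip\noindent{\em Case 4: $\gamma$ is dotted, in type B.}
If $n_i=q=0$, then $S$ fixes the object and $R_\gamma=R_{\gamma^\circ}$, so the previous cases apply. If $i$ is marked, put $\sigma=\sigma_i$, slide the $q$ pairs into $w_i$ and move $i$ to $\half$. This gives the word $A^\sigma_{n_i+q}$ at $\half$, with factor $t^{\sigma q/2}$. If $n_i=0<q$, slide the pairs to $\half$ instead. By part (ii), we obtain an extension of two objects of the same form, one for each $\sigma=\pm1$.

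By part (iv) and Case 1, the object with sign $\sigma$ contributes zero unless $\sigma_j\in\{0,\sigma\}$. In that case it contributes $Y(f')$ with shift
\[\sigma\bigl(\half q+(n_i+q)+p+\half(n_i+q+n_j-1)\bigr)=\sigma h.\]
If both signs contribute, we have \eqref{two} with $2h=4q+2p-1\ge3$. Localise to $J$, with $\fk$ orthosymplectic, and apply Proposition \ref{split}.

\medskip\noindent{\em Case 5: $\gamma$ is dotted, in type D.}
Slide the $q$ pairs to the origin and move $i$ to $1$. After $F_0$, the cup $\gamma'=(0,j)$ has $h'=q+n_i+p+\half(n_j-1)$. We have
\[h_\gamma=h'+(q+\half n_i),\qquad h_{\gamma^\circ}=h'-(q+\half n_i).\]
If $i$ is marked, part (v) and the undotted cases give the factor
\[t^{\sigma_i(q+n_i/2)}R_{\gamma'}=R_\gamma+R_{\gamma^\circ}.\]
If $n_i=q=0$, part (vi) gives the factor $2R_{\gamma'}=R_\gamma+R_{\gamma^\circ}$.

Let $n_i=0<q$. If $p=0$, first move $j$ to $2$. This does not alter the functor, as $F_0$ commutes with the functors $T$ at positions greater than $1$, and functors $T$ at disjoint pairs of positions commute. Localise to $J$, with $\fk$ orthosymplectic. Part (vi) gives
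\[\Theta_\gamma Y(f)\in t^{-q}R_{\gamma'}Y(f')\ast t^qR_{\gamma'}Y(f').\]
An exponent in the second term exceeds one in the first by $2q$ or, if $n_j=0$, by $2q\pm2h'$. This difference equals $1$ only if $p=n_j=0$. Apart from that case, Proposition \ref{split} gives the factor $(t^q+t^{-q})R_{\gamma'}=R_\gamma+R_{\gamma^\circ}$.

If $p=n_j=0$, then $R_{\gamma^\circ}=0$, and the factor $N$ is either $R_\gamma$ or $R_\gamma+t^{1/2}+t^{-1/2}$. Here $\fk=\osp(2q+2|2q)$ and $\lambda=0$. By Case 2 and Lemma \ref{cupP}, no diagram with an undotted cup occurs in $Y(f)$. So only one simple module occurs, and it is trivial since $\lambda=0$. Its total multiplicity is $N(1)2^{q-1}$, by Lemma \ref{cupP} and the theorem for $f'$. On the other hand, $X=\I_B^G(\C)$ is null and $\Hom^\bullet(X,\C)=\C$, so $X\cong K$ by Lemma \ref{koszul}. Hence $N(1)=2$ and $N=R_\gamma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
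The first claim is Proposition \ref{refl}. We prove the rest by induction on $r$, for all algebras at once. For $r=0$, $Y(f)$ is the typical simple module with the charge and indicator of $f$, by \cite{Pe}.

Let $r>0$. If $c$ has an undotted cup, choose a minimal undotted cup $\gamma$. Otherwise let $\gamma$ be the leftmost cup. Passing from $(f,c)$ to $(f',c')$ removes one pair and one cup from $J$, and no other cup has an end in $J$. So the polynomials of the other cups do not change. Unless $\gamma$ is dotted in type D, Lemma \ref{cupP} and Proposition \ref{cupY} give
\[[Y(f):L(c)]=[\Theta_\gamma Y(f):L(c')]=R_\gamma\,[Y(f'):L(c')],\]
as required. In the remaining case they give
\[[Y(f):L(c)]+[Y(f):L(c^\circ)]=(R_\gamma+R_{\gamma^\circ})\,[Y(f'):L(c')].\]
The diagram $c^\circ$ has an undotted cup, so its formula has just been proved, and we subtract it.
\end{proof}

\section{Vanishing and the generic region}\label{secappl}

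\begin{corollary}\label{nonzero}
All groups $\Gamma_k(G/B,\C_\lambda)$ vanish if and only if $\Delta^+_{\lambda+\rho}$ has a non-isotropic simple root.
\end{corollary}
\begin{proof}
We show by induction on $r$ that $Y(f)\ne0$ for alternating $f$, the case $r=0$ being known. Let $x$ be the largest position with $n_x>0$. If there is a vertex $i\le x$, join the last such vertex to the next one by an undotted cup $\gamma$. Otherwise let $\gamma$ be the dotted cup on the first two vertices. Then $R_\gamma\ne0$, so $\Theta_\gamma Y(f)\neq0$.
\end{proof}

\begin{corollary}
For $\gl(m|n)$, exactly one cohomology group is non-zero if and only if $\nu$ is regular and, strictly between any two vertices with opposite marks, there are more unmarked than marked vertices. This group has degree $d(\fb,\nu)$ and the character of a Kac module.
\end{corollary}
\begin{proof}
Regularity is necessary, as otherwise $\cE(\lambda)=0$. Assume the condition on the marks, and let $L(c)$ occur. We claim that each cup has exactly one marked end. If this holds for the cups inside $\gamma$, then $p=0$ and half of the vertices inside $\gamma$ are marked. Two unmarked ends would give $h_\gamma<0$. Two marked ends would have opposite marks, contrary to the condition. The claim follows, and all $R_\gamma=1$. The character is then that of $\pm\cE(\lambda)$.

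If the condition fails for two vertices, remove minimal cups with exactly one marked end between them, until all remaining vertices between them are marked. Two neighbouring vertices now have opposite marks. Removing that cup gives a singular alternating diagram. Its object is non-zero with zero Euler characteristic, so it has homology in at least two degrees. As the functors are exact, so does $Y(f)$.
\end{proof}

Call a regular diagram {\em sparse} if there are at least two unmarked vertices between any two marked ones and, in types B and D, before the first marked one. The $\Gamma^+$-generic weights of \cite{Co} satisfy
\[|\langle\nu,\alpha^\vee\rangle|>\half\sum_{\beta\in\Delta^+_{\ob}}|\langle\beta,\alpha^\vee\rangle|\qquad\mbox{for all }\alpha\in\Delta_{\oa}.\]
Except in type A with $r\le1$, where there is nothing to check, this forces the two positions preceding each marked vertex to exist and be empty. So these weights, and in particular the generic ones, are sparse.

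\begin{corollary}
If $f$ is sparse, the cohomology lies in degree $d(\fb,\nu)$. It has $2^r$ composition factors, obtained by joining each marked vertex to one of its two neighbours by an undotted cup. Its top is simple, and is obtained by joining the marks $+1$ to the right and the marks $-1$ to the left. Its socle is simple, with the opposite rule.
\end{corollary}
\begin{proof}
As in the previous proof, each undotted cup of a diagram which occurs has exactly one marked end. By sparseness it then encloses no vertices. A leftmost dotted cup $(i,j)$ would need a marked end. At least half of the vertices up to $j$ would then be marked, which is impossible. This proves the first two claims.

Let $r=1$. If the mark is $+1$, then $f$ is the diagram of a dominant regular $\nu$ for the Borel subalgebra of \cite{GS2}. So $Y(f)$ is a highest weight module of length two, whose top has its cup to the right. For the mark $-1$ we get the dual module, by \eqref{serre}.

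In general, let $L(c)$ be a quotient of $Y(f)$ and remove all cups of $c$ but one. The resulting exact functor sends $Y(f)$ to the object of a sparse diagram with $r=1$. By Lemma \ref{cupP}, it sends $L(c)$ to the simple module of the remaining cup. So this cup has the stated direction. Hence $c$ is unique, and it has multiplicity one. The socle is treated in the same way.
\end{proof}

\section{BBW theory for $D(2,1;\alpha)$, $F(4)$ and $G(3)$}\label{secexc}

Let $\fg$ be exceptional, with distinguished Borel subalgebra $\fb^d$. Note that $-1\in W$. We use the following result from \cite[Theorem 10.1]{Co} and \cite{Ge,Ma}. For regular $\nu$, one of two cases holds.
\begin{itemize}
\item[(a)] The objects $Y(\fb^d,\pm\nu)$ are a multiplicity free Kac module and its twisted dual, in degree $0$.
\item[(b)] There are simple modules $L_0\not\cong L_1$ such that the homology of both objects consists of $L_0$ and $L_1$. Here $L_0$ lies in degree $0$, while $L_1$ lies in degree $1$ for one object and in degree $-1$ for the other.
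\end{itemize}

\begin{theorem}\label{exc}
Consider any Borel subalgebra $\fb$ and any weight $\lambda$.

{\rm(i)} If $\Delta_\nu^+$ has a non-isotropic simple root, all cohomology vanishes.

{\rm(ii)} If $\nu$ is regular, then $Y(\fb,\nu)\cong Y(\fb^d,\nu)$ if $\Delta_\nu^+$ consists of roots of $\fb^d$, and $Y(\fb,\nu)\cong Y(\fb^d,-\nu)$ otherwise.

{\rm(iii)} In the remaining case, let $\beta$ be a simple root of $\Delta_\nu^+$. For a simple module $L$, put $b=\bigl|\sum_{j>0}(-1)^j[\cE(\lambda+j\beta):L]\bigr|$. Then $b\le2$. If $b=0$, then $L$ does not occur. Otherwise
\[\sum_k\,[\Gamma_k(G/B,\C_\lambda):L]\,t^k=t^{d(\fb,\nu)}\bigl(t^{b-1/2}+t^{1/2-b}\bigr).\]
\end{theorem}

A computation for the structure sheaf of $D(2,1;\alpha)$ is announced in \cite{SS}.

\begin{proof}
The defect is one, so non-proportional isotropic roots are never orthogonal. For regular $\nu$, the set $\Delta_\nu^+$ therefore has at most one element. Parts (i) and (ii) follow from Proposition \ref{refl}.

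In (iii), $\Delta_\nu^+$ has at least two simple roots, all isotropic. By the list of Dynkin diagrams in \cite{Kac}, it is of type $\mathfrak{sl}(2|1)$ or $D(2,1;\alpha')$. In both cases an element of its Weyl group sends $\Delta_\nu^+$ to $-\Delta_\nu^+$. By \eqref{serre}, $[Y(\fb,\nu):L]$ is invariant under $t\mapsto t^{-1}$. It thus suffices to compute it up to a power of $t$.

We may assume that $\beta$ is simple in $\Delta^+$, since this changes all Euler characteristics by a common sign. Let $\fb'$ be the odd reflection of $\fb$ in $\beta$, and let $P$ be generated by $B$ and $B'$. Put
\[X_j=X(\fb,\nu+j\beta),\qquad X'_j=X(\fb',\nu+j\beta),\qquad Z_j=\I_P^G(\C_{\lambda+j\beta}).\]
As in \cite[Section 6.2]{Co}, the two dimensional $\gl(1|1)$-modules give triangles
\[Z_{j-1}\to X_j\to Z_j\xrightarrow{u}tZ_{j-1},\qquad Z_j\to X_j'\to Z_{j-1}\xrightarrow{v}tZ_j.\]
The maps $u$ and $v$ are induced by the generators of the polynomial ring $S(\gl(1|1)_{\ob}^\ast)$, so they commute. Put $x=uv$.

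Suppose that $\nu+j\beta$ is singular. Then $\Delta^+_{\nu+j\beta}$ has a simple root $\beta'\ne\beta$. If $\beta'$ is non-isotropic, $X_j=0$. Otherwise $\beta+\beta'$ is non-isotropic and simple after the reflection, so $X_j'=0$. In both cases $(Z_{j-1},x)$ and $(Z_j,x)$ are isomorphic up to shift. In particular $X_0'=0$, and there is a triangle
\begin{equation}\label{cone}
X_0\to Z_0\xrightarrow{x}t^2Z_0.
\end{equation}
No even root of $\Delta_\nu$ is orthogonal to $\beta$, so there is a least $j>0$ with $\nu+j\beta$ regular. Up to shift, we may replace $Z_0$ in \eqref{cone} by $Z_{j-1}$.

Apply $\Hom(P_L,-)$ to all long exact sequences, where $P_L$ is the projective cover of $L$. In a degree $k$ where $X_j$ and $X_j'$ have no homology, $u$ and $v$ are injective on $H_k$ and surjective onto $H_k$. Hence the lowest and highest degrees of $Z_{j-1}\oplus Z_j$ are degrees in which $X_j\oplus X'_j$ has homology. This holds for every index. So $L$ does not occur in $Z_l$ for large $l$, and $b$ is the absolute value of $[Z_0:L]$ at $t=-1$.

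By (ii), $X_j$ and $X_j'$ are, after a common shift, the two objects in (a) or (b). Unless $L=L_1$ in case (b), $L$ occurs in them at most once, in degree $0$. The same then holds for $Z_{j-1}$. By \eqref{cone}, either $b=0$ and $L$ does not occur in $X_0$, or $b=1$ and it occurs once in each of two adjacent degrees.

For $L=L_1$, write the two triangles as $Z\to X\to Z'$ and $Z'\to X'\to Z$, where $[X:L]=t$ and $[X':L]=t^{-1}$. The homology of $Z$ and $Z'$ lies in degrees $-1,0,1$. The long exact sequences give
\[H_{\pm1}(Z')=0=H_0(Z),\qquad \C\cong H_1(Z)\xrightarrow{\sim}H_0(Z')\xrightarrow{\sim}H_{-1}(Z),\]
and the composite is $x$. If $Z_{j-1}=Z'$, we are in the case $b=1$ above. If $Z_{j-1}=Z$, then $b=2$, and \eqref{cone} shows that $L$ occurs once in each of two degrees differing by three.
\end{proof}

\end{document}
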